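\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\B{{\mathbb B}}
\def\U{\mathrm{U}}
\newcommand{\bs}{\backslash}
\newcommand{\vep}{\varepsilon}
\newcommand{\defeq}{\vcentcolon=}
\newcommand{\bfw}{\mathbf{w}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calZ}{\mathcal{Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ad}{Ad}
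\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title[Kodaira dimension of negatively curved orbifolds]
{The Kodaira dimension of negatively curved K\"ahler orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the variety underlying a compact K\"ahler orbifold with sectional curvature in $[-1,-\kappa^2]$ is of general type once its dimension $n$ exceeds a bound depending only on $\kappa$.
Nothing is assumed about the isotropy groups, the singularities or the K\"ahler class.
For K\"ahler--Einstein metrics, we also show that the canonical volume of a resolution equals the orbifold volume up to a relative error $e^{-cn}$.
The main tools are a dimension-free count of elliptic elements of age less than one, and a circle action, attached to each of them, which converts the obstruction to extending pluricanonical forms into a Riemannian volume.
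\end{abstract}

\maketitle

\section{Main results}

Modular varieties tend to be of general type when their dimension is large, even at full level.
This was found for $\mathcal{A}_g$ by Tai \cite{Tai}, Freitag \cite{Fre} and Mumford \cite{Mum}, and for orthogonal modular varieties by Kond\=o \cite{Kon}, Gritsenko, Hulek and Sankaran \cite{GHS}, and Ma \cite{Ma}.
For the complex ball $\B^n$, Horinaga, Maeda and Yamauchi \cite{HMY} treated arithmetic groups over imaginary quadratic fields of odd discriminant $-D<-3$, and obtained general type for all even $n>207$.
Horinaga and Maeda have since dealt with further unitary groups and with tube domains \cite{HM1,HM2}.
These proofs depend on the arithmetic of the group, which enters through the construction of cusp forms, through volume formulas, and through restrictions on the eigenvalues of torsion elements.

It is natural to ask whether the phenomenon itself is arithmetic.
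The ball is the place to test this.
It has non-arithmetic lattices in low dimensions \cite{DM}, and it belongs to a wider class of negatively curved K\"ahler manifolds, with compact examples that are not locally symmetric in every dimension $n\ge2$ \cite{MS,ST,GH}.
In this paper, we show that for compact quotients the phenomenon follows from curvature alone.

Fix $\kappa>0$, and consider a compact connected effective K\"ahler orbifold of complex dimension $n$ whose Riemannian sectional curvature satisfies
\begin{equation}\label{pinch}
-1\le \sec\le-\kappa^2. \tag{$\star$}
\end{equation}
Such an orbifold is developable \cite[Chapter III.$\mathcal{G}$]{BH}.
Its underlying space is therefore
\[X=\Gamma\bs Y,\]
where $(Y,\omega)$ is a complete simply connected K\"ahler manifold and $\Gamma$ is a discrete cocompact group of holomorphic isometries.
By \cite{Bai}, $X$ is a normal projective variety.
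We say that $X$ is of general type if a resolution $\widetilde X$ is.
Let $\lambda$ be the largest number with $-\Ric(\omega)\ge2\pi\lambda\,\omega$; by \eqref{pinch}, $2\pi\lambda\ge(2n-1)\kappa^2$.

\begin{thm}\label{main}
There are $N$ and $c>0$, depending only on $\kappa$, such that the following holds for every compact K\"ahler orbifold of dimension $n\ge N$ satisfying \eqref{pinch}.
\begin{enumerate}
\item (Kodaira dimension) The underlying variety $X$ is of general type.
\item (Canonical volume) We have
\[\vol(K_{\widetilde X})\ge(1-e^{-cn})\,\lambda^n\int_X\omega^n.\]
\end{enumerate}
\end{thm}

In particular, for $n\ge N$, no variety birational to a projective space, an abelian variety or a Calabi--Yau manifold underlies such an orbifold.
Let $K_{\mathrm{orb}}$ be the orbifold canonical class.
One always has $\vol(K_{\widetilde X})\le K_{\mathrm{orb}}^n$, so the theorem is nearly exact for Einstein metrics.

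\begin{cor}\label{cor}
If $n\ge N$ and the metric in Theorem \ref{main} is K\"ahler--Einstein, then
\[(1-e^{-cn})K_{\mathrm{orb}}^n\le\vol(K_{\widetilde X})\le K_{\mathrm{orb}}^n.\]
This applies, with $\kappa=1/2$, to $\Gamma\bs\B^n$ for every cocompact lattice $\Gamma\subset\mathrm{PU}(1,n)$, arithmetic or not.
\end{cor}

Curvature has been used before to bound the Kodaira dimension, notably by Bakker and Tsimerman \cite{BT} for complex hyperbolic manifolds with cusps and by Guenancia \cite{Gue} for negative holomorphic sectional curvature.
These results concern manifolds.
For singular quotients of bounded domains, Cadorel, Diverio and Guenancia \cite{CDG} gave criteria that take the isotropy groups as input.
In Theorem \ref{main}, torsion is the entire difficulty, since $K_{\mathrm{orb}}$ is ample from the outset.
Even the bigness of $K_X$ would not suffice, because the singularities of $X$ need not be canonical.
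The isotropy elements responsible for this may have arbitrary order and fixed loci of arbitrary codimension.

The closest analogue of our statement is Vinberg's theorem \cite{Vin} that real hyperbolic spaces of large dimension have no cocompact reflection groups.
As there, the point is that fixed loci cannot be plentiful in large dimension.
We have no polyhedron to work with, and we use the growth of tubes in place of combinatorics.

\begin{rem}
Some lower bound on $n$ is necessary, as the rational examples of \cite{DM} show.
Nonpositive curvature is not enough, since $(\mathbb{P}^1)^n$ is a compact quotient of the polydisc.
We do not compute $N$, and we do not treat cusps.
Thus Theorem \ref{main} does not recover the explicit bounds of \cite{HMY}, which concern non-compact quotients.
\end{rem}

\section{Strategy of the proof}

\subsection{Obstruction spaces}
Let $\gamma\in\Gamma\smallsetminus\{1\}$ have finite order.
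Its fixed locus $F_\gamma$ is a connected, totally geodesic complex submanifold, on which the centralizer $Z_\gamma$ acts cocompactly.
Write the eigenvalues of $d\gamma$ along $F_\gamma$ as $e^{2\pi ia_j}$ with $0\le a_j<1$.
We call the $a_j$ the \emph{angles} of $\gamma$, and put
\[\age(\gamma)\defeq\sum_j a_j,\qquad b(\gamma)\defeq\min\{a_j\mid a_j\ne0\}.\]
We say that $\gamma$ is \emph{critical} if $\age(\gamma)<1$ and all $a_j\le3/4$.

In local coordinates $z_j$ diagonalizing $\gamma$, let $v_\gamma$ be the monomial valuation with $v_\gamma(z_j)=a_j$.
It does not depend on the coordinates, because a monomial with eigenvalue $e^{2\pi ia_j}$ has weight at least $a_j$.
The following is a form of the Reid--Tai criterion \cite{Rei,Tai} which includes the branch divisors.

\begin{lem}\label{lem:RT}
Let $s$ be a $\Gamma$-invariant section of $K_Y^{\otimes m}$.
If $v_\gamma(s)\ge m$ for every critical $\gamma$, then $s$ defines a regular $m$-canonical form on $\widetilde X$.
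\end{lem}

We measure these vanishing conditions as follows.
A \emph{weighted locus} $\bfw=(F,a,\Lambda)$ is a triple of one of two kinds:
\begin{enumerate}
\item[(i)] $F=F_\gamma$, the normal weights $a_j$ are the nonzero angles of $\gamma$, and $\Lambda=Z_\gamma$;
\item[(ii)] $F=F_\gamma$, all normal weights equal one positive number, and $\Lambda$ is the stabilizer $\Gamma_F$ of $F$.
\end{enumerate}
It defines a monomial valuation $v_\bfw$.
On the total space of the normal bundle $N_F$, set
\[\omega_N\defeq\omega|_F+\frac i2\partial\overline\partial|z|^2,\qquad H\defeq\pi\sum_j a_j|z_j|^2.\]
The bisectional curvature of $Y$ lies between two negative constants depending only on $\kappa$.
Hence, at $z\in N_F$, the form $\omega_N$ is the sum of the Euclidean form of the fiber and a horizontal form $\omega|_F+\Theta_z$ with
\begin{equation}\label{eq:Theta}
c|z|^2\omega|_F\le\Theta_z\le C|z|^2\omega|_F.
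\end{equation}
In particular, $\omega_N$ is K\"ahler. We define the \emph{obstruction volume}
\[P_\bfw(t)\defeq\int_{\Lambda\bs\{H\le t\}}\frac{\omega_N^n}{n!},\]
and write $P_\gamma$ in case (i).
Let $V\defeq\int_X\omega^n/n!$.

\begin{prop}\label{prop:count}
Let $\bfw_1,\dots,\bfw_k$ be weighted loci with $\sum_iP_{\bfw_i}(2/\lambda)\le\theta V$, where $\theta<1$.
For large divisible $m$, the invariant sections $s$ of $K_Y^{\otimes m}$ with $v_{\bfw_i}(s)\ge2m$ for all $i$ form a space of dimension at least $(1-\theta)V(\lambda m)^n-o(m^n)$.
\end{prop}

This plays the role of the comparison of Hirzebruch--Mumford volumes in \cite{Ma,Mae,HMY}.

\subsection{Estimation of the obstruction spaces}
The heart of the paper is the following estimate.

\begin{thm}\label{thm:obstruction}
For $n\ge N$, there are finitely many weighted loci $\bfw_i$ such that:
\begin{enumerate}
\item[(A)] an invariant section $s$ of $K_Y^{\otimes m}$ with $v_{\bfw_i}(s)\ge2m$ for all $i$ has $v_\gamma(s)\ge m$ for every critical $\gamma$;
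\item[(B)] $\sum_iP_{\bfw_i}(2/\lambda)\le e^{-cn}V$.
\end{enumerate}
\end{thm}

\subsection{Outline of the proof}
The level $2/\lambda$ is $O(1/n)$, while negative curvature makes obstruction volumes grow very fast with the level.
It is therefore enough to control them at a level independent of $n$.
We compare them there with the volumes of regions on which $\gamma$ has small displacement, and we bound the overlap of those regions.

If $b(\gamma)$ is bounded below, then $F_\gamma$ has bounded codimension.
We gain only a factor $e^{cn}$, so we need a subexponential bound for the overlap.
This comes from a linear version of the sunflower argument of Erd\H{o}s and Rado \cite{ER}.

If $b(\gamma)$ is small, we gain much more, but the region extends arbitrarily far from $F_\gamma$, where comparison geometry is too crude.
We embed $\gamma$ in a smooth circle action on the whole region and apply the Duistermaat--Heckman theorem \cite{DH}.
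Circle actions on thin regions are familiar from Cheeger and Gromov \cite{CG}.
We need estimates that do not depend on $n$, and we obtain them by taking a logarithm of $\gamma$ in the frame bundle.

The Margulis lemma is not available for these counts, as its constant depends on $n$.
We replace it by the commutator estimates of Zassenhaus and Buser--Karcher \cite{BK}, together with Fekete's theorem on integer polynomials \cite{Fek}.

\subsection{Organization of the paper}
Section \ref{sec:forms} proves Lemma \ref{lem:RT} and Proposition \ref{prop:count}.
Section \ref{sec:small} studies isometries close to the identity, and Section \ref{sec:count} counts critical elements.
The circle action is built in Section \ref{sec:circle}.
Section \ref{sec:end} proves Theorems \ref{thm:obstruction} and \ref{main}.

\section*{Notation and conventions}
The letters $C$ and $c$ denote positive constants that depend only on $\kappa$ and may change from line to line.
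The same holds for implied constants.
We always assume that $n$ is large in terms of $\kappa$.
The norm $\|\cdot\|$ is the operator norm.
We write $\Vol$ for Riemannian volume and $\vol$ for the volume of a cohomology class.
When a group $\Lambda$ acts on $F$ with a finite kernel, $\Vol(\Lambda\bs F)$ is divided by the order of that kernel.
Tangent spaces at two points of $Y$ are identified by parallel transport along the segment joining them.
Recall that $\Gamma$ has finitely many conjugacy classes of elements of finite order.

\section{Pluricanonical forms and weighted loci}\label{sec:forms}

\subsection{Proof of Lemma \ref{lem:RT}}
Take a prime divisor of $\widetilde X$ and a prime divisor above it in the normalization of $Y\times_X\widetilde X$.
Let $\nu$ be the order of vanishing along the latter.
At a general point, the covering is $(u,u')\mapsto(u^e,u')$, and some $\gamma\in\Gamma$ acts by $(u,u')\mapsto(e^{2\pi i/e}u,u')$.
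We must show $\nu(s)\ge m(e-1)$, which is clear for $e=1$.

Let $e>1$, and diagonalize $\gamma$ at the image point in $Y$.
Then $\nu(z_j)\equiv ea_j\bmod e$, so $\nu(z_j)\ge ea_j$.
Consequently $\nu(dz_1\wedge\dots\wedge dz_n)\ge e\cdot\age(\gamma)-1$, and
\[\nu(s)\ge e\,v_\gamma(s)+m\bigl(e\cdot\age(\gamma)-1\bigr).\]
It suffices to show $v_\gamma(s)\ge m(1-\age(\gamma))$.
This holds if $\age(\gamma)\ge1$ or if $\gamma$ is critical.

In the remaining case, we may assume $a_1=1-\eta$ with $\sum_{j\ge2}a_j<\eta<1/4$.
Choose an integer $q$ with $1/4\le q\eta<1/2$.
The angles of $\gamma^q$ are $1-q\eta$ and $qa_j$ for $j\ge2$.
Hence $\gamma^q$ is critical and $v_{\gamma^q}\le qv_\gamma$.
This gives $v_\gamma(s)\ge m/q\ge m\eta\ge m(1-\age(\gamma))$. \qed

\subsection{Proof of Proposition \ref{prop:count}}
Since $[\omega]$ need not be rational, we use the following result.

\begin{thm}[{\cite[Theorem C]{WN}, \cite[Theorem 1.1]{Vu}}]\label{thm:Vu}
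Let $\beta$ be a big class on a compact K\"ahler manifold $Z$ of dimension $n$, let $E_i$ be smooth prime divisors, and let $x_i\in\R$. Then
\[\frac{d}{dt}\Big|_{t=0}\vol\Bigl(\beta+t\sum_i x_iE_i\Bigr)=n\sum_i x_i\vol_{Z|E_i}(\beta).\]
Here $\vol_{Z|E}(\beta)$ is the supremum of $\int_{E\smallsetminus\mathrm{Sing}\,T}T^{n-1}$ over the K\"ahler currents $T\in\beta$ with analytic singularities. It is zero if all of them are singular along $E$.
\end{thm}

Take a $\Gamma$-equivariant modification of $Y$ dominating the weighted blow-ups of all translates of the $\bfw_i$, divide by $\Gamma$, and resolve.
We obtain a projective resolution $\mu\colon Z\to X$, smooth prime divisors $E_i\subset Z$, and numbers $c_i>0$ with $v_{\bfw_i}=c_i\ord_{E_i}$ on $\C(X)$.
If two $E_i$ coincide, we discard the weaker condition.
The class $\alpha\defeq\mu^*[\omega]$ is nef, with $\alpha^n=n!\,V$.
Put $\beta_t\defeq\alpha-t\sum_i E_i/c_i$.

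Fix $i$, write $\bfw_i=(F,a,\Lambda)$, and let $\mathbb{E}$ be the exceptional divisor of its weighted blow-up.
An element of $\Gamma$ that preserves $v_{\bfw_i}$ preserves $F$ and the weight filtration of $N_F$.
Being unitary, it preserves the weight spaces, so it lies in $\Lambda$.
Thus $E_i$ is birational to $\Lambda\bs\mathbb{E}$.

For $t>0$, the orbifold $\Lambda\bs\mathbb{E}$ is the reduction of $(\Lambda\bs N_F,\omega_N)$ at $H=t$.
The reduced form $\omega_t$ is K\"ahler.
Write $a_j=k_j/e$ with coprime integers $k_j$ and a real number $e>0$, so that $v_{\bfw_i}=e^{-1}\ord_{\mathbb{E}}$.
Then $\omega_t$ represents the restriction of $[\omega]-te\,\mathbb{E}$.
If $\iota$ is the order of the subgroup of $\Lambda$ acting trivially on $\mathbb{E}$, then $c_i=\iota/e$, and a general orbit of the Hamiltonian flow of $H$ on $\Lambda\bs N_F$ has period $e/\iota$.
Therefore
\[P_{\bfw_i}'(t)=\frac1{c_i}\int_{\Lambda\bs\mathbb{E}}\frac{\omega_t^{n-1}}{(n-1)!},\]
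the integral being taken over the underlying space.

Let $T\in\beta_t$ be as in Theorem \ref{thm:Vu} and not singular along $E_i$.
Then $T+t\sum_j[E_j]/c_j$ is the pullback of a closed positive current in $[\omega]$.
Lift that current to the weighted blow-up of $Y$, subtract $te[\mathbb{E}]$, and restrict to $\mathbb{E}$.
We get a closed positive current on $\Lambda\bs\mathbb{E}$ in the class $[\omega_t]$, which agrees generically with $T|_{E_i}$.
The Monge--Amp\`ere mass of its smooth part is at most $\int\omega_t^{n-1}$ by \cite{Bou}, applied on a resolution.
Theorem \ref{thm:Vu} now gives
\[\frac d{dt}\vol(\beta_t)\ge-n!\sum_iP'_{\bfw_i}(t)\]
as long as $\beta_t$ is big.
By continuity of the volume, $\beta_t$ stays big up to $t=2/\lambda$, and $\vol(\beta_{2/\lambda})\ge n!(1-\theta)V$.

Finally, $\mu^*K_{\mathrm{orb}}-\lambda\alpha$ is nef.
Hence the $\R$-divisor $\mu^*K_{\mathrm{orb}}-2\sum_iE_i/c_i$ has volume at least $n!(1-\theta)V\lambda^n$, which is the assertion. \qed

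\subsection{Growth of obstruction volumes}
\begin{lem}\label{lem:growth}
For $0<t\le T$, we have $P_\gamma(t)\le\bigl(C(b(\gamma)+t)/T\bigr)^nP_\gamma(T)$.
\end{lem}
\begin{proof}
Let $l$ be the codimension of $F_\gamma$, and order the angles so that $a_1=b\defeq b(\gamma)$.
Let $A$ be $\Vol(Z_\gamma\bs F_\gamma)$ times the Euclidean volume of a fiber of $\{H\le1\}$.
By \eqref{eq:Theta},
\[P_\gamma(t)\le At^l(1+Ct/b)^{n-l}.\]
The condition $\pi b|z_1|^2\ge T/2$ cuts out the proportion $2^{-l}$ of each fiber of $\{H\le T\}$.
Hence $P_\gamma(T)\ge A(T/2)^l(cT/b)^{n-l}$.
Dividing proves the lemma.
\end{proof}

\section{Isometries with small displacement}\label{sec:small}

\subsection{Comparison estimates}
For $\gamma\in\Gamma$ and $x\in Y$, put $d_x(\gamma)\defeq d(x,\gamma x)$.
Let $r_x(\gamma)\in\U(T_xY)$ be $d\gamma$ followed by parallel transport back to $x$.
Let $m_x(\gamma)$ be the affine map $v\mapsto r_x(\gamma)v+\exp_x^{-1}(\gamma x)$, regarded as a linear map of $T_xY\oplus\C$.
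Set
\[L_x(\gamma)\defeq m_x(\gamma)-1,\qquad|\gamma|_x\defeq\|L_x(\gamma)\|.\]
The next estimates are standard. What matters is that the constants do not involve $n$.

\begin{lem}\label{lem:comp}
Let $A\subsetneq Y$ be a complete connected totally geodesic submanifold.
\begin{enumerate}
\item If $d_x(\gamma),d_x(\gamma')\le1$, then $\|m_x(\gamma\gamma')-m_x(\gamma)m_x(\gamma')\|\le Cd_x(\gamma)d_x(\gamma')$.
\item $\|r_x(\gamma)-r_y(\gamma)\|\le C(d_x(\gamma)+d_y(\gamma))$.
\item $|\gamma|_y\le2e^{Cd(x,y)}|\gamma|_x$.
\item Suppose $\gamma A=A$. Let $p$ be the projection of $x$ to $A$, and let $y\in[p,x]$. Then $d_y(\gamma)\le d_x(\gamma)$. If $\gamma p=p$ and $d_x(\gamma)\le1$, then $d_y(\gamma)\le Ce^{-\kappa d(x,y)}d_x(\gamma)$.
\item The normal exponential map of $A$ has Jacobian at least $1$. The map that pushes $Y\smallsetminus A$ away from $A$ by a distance $R$ is injective, with Jacobian at least $(\cosh\kappa R)^{2n-1}$.
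\end{enumerate}
\end{lem}
\begin{proof}
The holonomy around a disc differs from the identity by at most $C$ times its area.
Item (1) follows from this and from the comparison of a small geodesic triangle with its development; see \cite[Chapters 2 and 6]{BK}.
For (2), divide the quadrilateral $x,\gamma x,\gamma y,y$ into two triangles, and note that a geodesic cone over a segment of length $d$ has area at most $d/\kappa$.
For (3), the derivatives of $d_x(\gamma)$ and $r_x(\gamma)$ along a unit vector are bounded by $\|r_x(\gamma)-1\|$ and $Cd_x(\gamma)$, respectively.
Item (4) follows from convexity of the displacement and comparison with curvature $-\kappa^2$.
Item (5) follows from Rauch's theorem and the lower bound $\kappa\tanh\kappa\rho$ for the principal curvatures of the hypersurface at distance $\rho$ from $A$.
\end{proof}

We record three consequences of (1), omitting $x$.
They hold when $\sum|\alpha_i|$, $|\alpha|$, $|\beta|$ and $d(\gamma)$ are at most a small constant:
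\begin{align}
\Bigl\|L(\alpha_1^{\pm1}\cdots\alpha_k^{\pm1})-\sum\pm L(\alpha_i)\Bigr\|&\le C\Bigl(\sum|\alpha_i|\Bigr)^2,\label{eq:sum}\\
|[\alpha,\beta]|&\le C|\alpha||\beta|,\label{eq:comm}\\
\|L(\gamma\alpha\gamma^{-1})-m(\gamma)L(\alpha)m(\gamma)^{-1}\|&\le Cd(\gamma)|\alpha|.\label{eq:conj}
\end{align}
The first is an induction.
For the others, apply (1) to $[\alpha,\beta]\cdot\beta\alpha=\alpha\beta$ and to $\gamma\alpha\gamma^{-1}\cdot\gamma=\gamma\alpha$, and absorb the error term involving the unknown norm.

For $\gamma$ of finite order, let $\rho_\gamma\in\U(T_xY)$ be the differential of $\gamma$ at the fixed point nearest to $x$, transported to $x$.
We let it act trivially on the summand $\C$. By (2),
\begin{equation}\label{eq:rho}
\|m_x(\gamma)-\rho_\gamma\|\le Cd_x(\gamma).
\end{equation}

\subsection{Abelian subgroups}
A virtually nilpotent subgroup $\Lambda$ of the hyperbolic group $\Gamma$ is finite or preserves a unique geodesic line \cite{BH}.
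We call its fixed locus, respectively this line, the \emph{core} of $\Lambda$.
For $p$ in the core, $m_p$ is a faithful representation of $\Lambda$, and the equivalence class of the representation $r_p$ does not depend on $p$.

An infinite nilpotent $\Lambda$ has infinite center, so it acts on its core by translations.
If $\Lambda$ is abelian, we diagonalize $r_p$.
An element is then determined by its translation length $\tau\in\R$, which is zero if $\Lambda$ is finite, and its angles in $(\R/\Z)^n$.
The lifts of these data form a discrete subgroup $\calL\subset\R\times\R^n$ with a surjection $\exp\colon\calL\to\Lambda$.
If $\Lambda$ is finite, $\calL$ has rank $n$.

\begin{lem}\label{lem:Z}
There is $0<\delta<1$, depending only on $\kappa$, such that $\calZ_x\defeq\langle\alpha\in\Gamma\mid|\alpha|_x\le\delta\rangle$ is abelian for every $x$.
\end{lem}
\begin{proof}
By \eqref{eq:comm} and discreteness, all long iterated commutators of the generators are trivial.
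Thus $\calZ_x$ is nilpotent.
Let $p$ be the projection of $x$ to its core.
By Lemma \ref{lem:comp} (2) and (4), the generators satisfy $\|r_p(\alpha)-1\|\le C\delta<1$.

If $r_p(\calZ_x)$ were not abelian, it would contain a nontrivial central commutator $[A,B]$ with $A$ the image of a generator.
On an eigenspace of $[A,B]$ with eigenvalue $\zeta\ne1$, the spectrum of $A$ would be stable under multiplication by $\zeta$.
This contradicts $\|A-1\|<1$.
Hence $r_p(\calZ_x)$ is abelian, and so is $\calZ_x$.
\end{proof}

\begin{lem}\label{lem:div}
There is $0<c_0<1/2$, depending only on $\kappa$, with the following property.
Let $\Lambda\subset\Gamma$ be abelian, $\ell\in\calL$, $q\in\Z_{>0}$ and $y\in Y$.
If the angles of $q\ell$ have absolute value at most $c_0$ and $d_y(\exp q\ell)\le c_0$, then $|\exp\ell|_y\le1/q$.
\end{lem}
\begin{proof}
Put $\beta=\exp\ell$, and let $p$ be the projection of $y$ to the core.
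Then $q|\beta|_p\le Cc_0$.
For $z\in[p,y]$, Lemma \ref{lem:comp} (2) and (4) give $|\beta^q|_z\le Cc_0$.
By \eqref{eq:sum}, there is $0<c_1<1$ such that $q|\beta|_z\le c_1$ implies $q|\beta|_z\le2|\beta^q|_z\le2Cc_0$.
If $2Cc_0<c_1$, the continuous function $q|\beta|_z$ therefore never reaches $c_1$ on $[p,y]$.
\end{proof}

\subsection{The thin part}
Define a positive $\Gamma$-invariant function by
\[D(x)\defeq\min\Bigl\{\delta,\ \min_{\gamma\ne1}|\gamma|_x\Bigr\}.\]

\begin{prop}\label{prop:tail}
There is $0<\sigma<1$, depending only on $\kappa$, with $\int_XD^{-\sigma n}\le C^nV$.
\end{prop}
\begin{proof}
Let $A$ be the core of a nontrivial cyclic subgroup.
Let $U_A(s)$ be the set of $x$ such that $|\gamma|_x<s$ for some $\gamma\ne1$ with core $A$.
A point $y$ lies in at most $2^n+1$ of the sets $U_A(\delta)$.
Indeed, the elements of infinite order in $\calZ_y$ share one core, and the fixed loci of the others correspond to coordinate subspaces for a common eigenbasis.
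Summing over $\Gamma$-orbits of cores, we get
\[\sum_A\Vol(\Gamma_A\bs U_A(\delta))\le(2^n+1)V.\]
For $s<\delta/2$, define $R$ by $2e^{CR}s=\delta$.
By Lemma \ref{lem:comp} (3), pushing away from $A$ by $R$ sends $U_A(s)\smallsetminus A$ into $U_A(\delta)$.
By Lemma \ref{lem:comp} (5),
\[\Vol\{x\in X\mid D(x)<s\}\le(2^n+1)(\cosh\kappa R)^{-n}V\le C^ns^{cn}V.\]
Take $\sigma\le c/2$ and sum over dyadic values of $s$.
\end{proof}

\subsection{A substitute for the Margulis lemma}
We use Fekete's theorem in the following form \cite{Fek}, \cite[Section 6.1]{Rum}.
If $E\subset\C$ is compact, stable under conjugation and of capacity less than one, then some monic $f\in\Z[z]$ has $\sup_E|f|<1$.
The capacity condition holds for every proper closed subset of the unit circle.

\begin{lem}\label{lem:Fekete}
Let $\vep_1>0$ be small in terms of $\kappa$, and let $\gamma$ be critical with $d_x(\gamma)\le\vep_1$.
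Then $\gamma$ normalizes an abelian subgroup containing all $\alpha\in\Gamma$ with $|\alpha|_x\le\vep_1$.
\end{lem}
\begin{proof}
The eigenvalues of $\Ad\rho_\gamma$ on $\mathrm{End}(T_xY\oplus\C)$ are $e^{2\pi i(a_j-a_k)}$, where $a_0=0$.
At most three angles exceed $1/4$, and at most $1000$ exceed $10^{-3}$.
Give the circle length one.
The eigenvalues with negative real part then lie in the union of six arcs of length $10^{-3}$ and $6000$ points.
So the spectrum misses an arc of length $10^{-5}$.

It follows that the spectrum lies in $\{\chi=1\}$, where $\chi$ belongs to a fixed finite list of smooth functions on the circle, each with proper, conjugation-stable support.
Choose a monic $f_0\in\Z[z]$ with $|f_0|<1$ on the support of $\chi$.
Since $\Ad\rho_\gamma$ is an isometry for the operator norm, the norm of $f_0^k(\Ad\rho_\gamma)$ is at most the sum of the absolute values of the Fourier coefficients of $\chi f_0^k$.
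This sum tends to zero as $k\to\infty$, because $\chi f_0^k\to0$ in $C^2$.
Hence there is a monic $f=\sum_{j\le d}f_jz^j\in\Z[z]$, from a fixed finite list, with $\|f(\Ad\rho_\gamma)\|\le1/4$.

Let $|\alpha|_x\le\vep_1$.
By \eqref{eq:conj}, the elements $\alpha_j\defeq\gamma^j\alpha\gamma^{-j}$ with $0\le j\le d$ lie in $\calZ_x$.
By \eqref{eq:sum}, \eqref{eq:conj} and \eqref{eq:rho}, the element $\alpha'\defeq\prod_j\alpha_j^{f_j}$ satisfies
\[L_x(\alpha')=f(\Ad\rho_\gamma)L_x(\alpha)+O(\vep_1^2).\]
Thus $|\alpha'|_x\le\vep_1$.
Let $\Lambda\subset\calZ_x$ be generated by the $\alpha_j$ with $0\le j<d$, for all such $\alpha$.
It contains $\alpha'$, and hence $\alpha_d$, as $f$ is monic.
So $\gamma\Lambda\gamma^{-1}\subset\Lambda$, with equality because $\gamma$ has finite order.
\end{proof}

\section{Counting critical elements}\label{sec:count}

\subsection{Commuting families}
\begin{prop}\label{prop:families}
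Let $\vep>0$ be small in terms of $\kappa$.
For every $x$, the critical elements with $d_x(\gamma)<\vep$ can be divided into at most $C^nD(x)^{-2}$ families, each consisting of at most $(2/D(x))^n$ pairwise commuting elements.
\end{prop}
\begin{proof}
Fix $\vep_1$ as in Lemma \ref{lem:Fekete}, small compared with $c_0$.
For critical $\gamma$, the trace norm of $\rho_\gamma-1$ is at most $2\pi$.
So $\rho_\gamma-1$ is within $\eta$ of an operator of rank at most $2\pi/\eta$ and norm at most $2$.
These operators have an $\eta$-net of size $C(\eta)^n$.
Take $\eta$ and $\vep$ small compared with $\vep_1$.
By \eqref{eq:rho} and Lemma \ref{lem:comp} (1), our elements fall into $C^n$ cells, in each of which $|\gamma^{-1}\gamma'|_x\le\vep_1$.

Fix $\gamma_0$ in a cell, and let $\Lambda$ be the abelian group given by Lemma \ref{lem:Fekete}.
The members of the cell have the form $\gamma_0\alpha$ with $\alpha\in\Lambda$ and $|\alpha|_x\le\vep_1$.
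At a point of the core of $\langle\gamma_0,\Lambda\rangle$, the element $\gamma_0$ permutes the isotypic components of $\Lambda$ in the tangent space.
A cycle of $k$ components of dimension $d$ contributes at least $d(k-1)/2$ to $\age(\gamma_0)$.
Hence $\gamma_0$ preserves all components, except that it may exchange two lines.

The commutators $\alpha^{-1}\gamma_0^{-1}\alpha\gamma_0\in\Lambda$ have norm at most $C\vep_1$ at $x$.
By the above and Lemma \ref{lem:comp} (2) and (4), they have lifts with angles $O(\vep_1)$ in
\[\calL'\defeq\calL\cap\{(\tau;\theta,-\theta,0,\dots,0)\},\]
which has rank at most two.
Put $q=\lfloor1/D(x)\rfloor+1\le 2/D(x)$.
If two of these lifts differ by $q\ell$ with $\ell\in\calL'$, then Lemma \ref{lem:div} gives $|\exp\ell|_x<D(x)$, so the two commutators coincide.
The commutators therefore take at most $q^2$ values, and we divide the cell into families according to this value.

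If $\gamma_0\alpha$ and $\gamma_0\alpha'$ lie in one family, then $\alpha^{-1}\alpha'$ commutes with $\gamma_0$ and with $\alpha$.
So the two elements commute.
A family thus generates a finite abelian group.
Apply the same argument modulo $q$ in its lattice, of rank $n$, to the quotients of the members by a fixed member.
It shows that the family has at most $q^n$ members.
\end{proof}

\subsection{The scales of the angles}
A commuting family of critical elements has a common fixed point and a common eigenbasis there.
Each member is determined by its vector of angles $(a_1,\dots,a_n)$.
We call $(\lfloor\log_2a_j\rfloor)_j\in(\Z\cup\{-\infty\})^n$ its \emph{pattern}.
The angles may be arbitrarily small, but the number of patterns is controlled by $D$.

\begin{prop}\label{prop:patterns}
A commuting family of critical elements with $d_x(\gamma)\le1$ has at most $\bigl(C\log(n/D(x))\bigr)^n$ patterns.
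\end{prop}
\begin{proof}
For a pattern $k$, let $R_j$ be the number of distinct values $k_j'>k_j$ taken by patterns $k'$ of the family with $k'_i=k_i$ for all $i<j$.
The sequence $(R_j)$ determines $k$.
So it suffices to show that $R\defeq\sum_jR_j$ is at most $Cn\log(n/D(x))$. We may assume $R\ge1$.

For each $j$, discard the smallest $\lceil\log_24R\rceil$ of the $R_j$ values, and keep every second one of those remaining.
For each value kept, choose an angle vector realizing it.
This yields
\[R'\ge\tfrac12\bigl(R-n\lceil\log_24R\rceil\bigr)\]
vectors, which we order by increasing $j$ and then by decreasing value.
Consider a vector chosen for the index $j$ and the value $h$.
Its $j$-th coordinate is at least $2^h$.
The $j$-th coordinates of the later vectors with the same index sum to less than $\frac23\cdot2^h$.
Those of the vectors with larger index sum to at most $R\,2^{k_j+1}\le\frac14\cdot2^h$.
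Hence the $2^{R'}$ subset sums are distinct.
They lie in $\calL\cap[0,R]^n$, where $\calL$ is the lattice of the finite group generated by the family.

Let $q$ be a positive integer, and suppose $2^{R'}>(CRq)^n$.
Then two subset sums lie in a common cube of side $c_0$ and differ by $q\ell$ with $0\ne\ell\in\calL$.
Let $p$ be the projection of $x$ to the core, and let $y\in[p,x]$ be at distance $\min\{d(p,x),C\log2R\}$ from $x$.
By Lemma \ref{lem:comp} (4), every member of the family moves $y$ by at most $c_0/R$.
So $d_y(\exp q\ell)\le c_0$.
Lemmas \ref{lem:div} and \ref{lem:comp} (3) give
\[|\exp\ell|_x\le(2R)^{C_1}/q,\]
with $C_1$ depending only on $\kappa$.
We have $\exp\ell\ne1$, since $\ell$ is nonzero and has angles smaller than $1/2$.
This is impossible for $q=\lfloor(2R)^{C_1}/D(x)\rfloor+1$.

We conclude that $2^{R'}\le(CRq)^n$ for this $q$.
Thus $R\le Cn\log(2R/D(x))$, which implies the required bound.
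\end{proof}

\subsection{Fixed loci of bounded codimension}
\begin{prop}\label{prop:sunflower}
Given $k\in\Z_{>0}$ and $0<s\le\delta$, there are $r_0,C_2>0$, depending only on $\kappa,k,s$, such that the following holds for large $n$.
If $D(x)\ge s$, then at most $n^{C_2}$ elements of $\Gamma$ have a fixed locus of codimension at most $k$ passing within distance $r_0$ of $x$.
\end{prop}
\begin{proof}
For such an element, write $\rho_\gamma=1+B_\gamma(u_\gamma-1)B_\gamma^*$, with $u_\gamma\in\U(k)$ and $B_\gamma\colon\C^k\to T_xY$ an isometric embedding.
Call a family an \emph{$\eta$-sunflower} if there are $u\in\U(k)$ and a Hermitian matrix $0\le S\le1$ such that
\[\|u_\gamma-u\|\le\eta,\qquad\|B_\gamma^*B_{\gamma'}-S\|\le\eta\quad(\gamma\ne\gamma').\]

\emph{Step 1. A family with more than $n^{C(k,\eta)}$ members contains an $\eta$-sunflower with $n^2$ members.}
Start with the subspace $W=0$, and let $Q$ denote the projection onto $W^\perp$.
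Choose a maximal subfamily in which $\|B_\gamma^*QB_{\gamma'}\|\le\eta/2$ for $\gamma\ne\gamma'$.
If it has at least $n^3$ members, stop.
Otherwise one of its members $\gamma'$ violates this inequality against a proportion at least $1/(2n^3)$ of the current family.
Keep only those elements $\gamma$, and add the image of $B_{\gamma'}$ to $W$.
For each of them, $\operatorname{tr}(B_\gamma^*QB_\gamma)$ drops by at least $\eta^2/4$.

The process therefore stops after at most $4k/\eta^2$ steps, with $\dim W$ bounded independently of $n$.
Among the $n^3$ elements obtained, we can find $n^2$ for which the pairs $(u_\gamma,(1-Q)B_\gamma)$ are within $\eta/8$ of each other.
They form an $\eta$-sunflower.

\emph{Step 2. Words with almost orthogonal supports.}
From a block $\rho_1,\dots,\rho_{m+2}$ of distinct members of a sunflower, form
\[h\defeq w\,\rho_1^{-1}\rho_2\,w^{-1},\qquad w\defeq\rho_{m+2}\cdots\rho_3.\]
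We claim that there are $\eta$ and $m_0$, depending only on $k$ and $s$, such that every $\eta$-sunflower admits an $m\le m_0$ with
\begin{equation}\label{eq:orth}
\|(h-1)(h'-1)\|<s^2/100
\end{equation}
whenever $h$ and $h'$ come from disjoint blocks.
For fixed $m$, the left side is a continuous function of the $u_\gamma$ and of the Gram matrix $(B_\gamma^*B_{\gamma'})$.
The pairs $(u,S)$ form a compact set.
So it suffices to find $m$ for a given pair $(u,S)$ and $\eta=0$.

In that case, we may assume that $B_i=(S^{1/2},(1-S)^{1/2})$ maps into $W\oplus W_i$, where $W,W_1,W_2,\dots$ are mutually orthogonal copies of $\C^k$.
The compression $J$ of $\rho_i$ to $W$ is a contraction independent of $i$.
Decompose $W=W'\oplus W''$ orthogonally so that $J$ is unitary on $W'$ and $J^m\to0$ on $W''$.
Every $\rho_i$ acts on $W'$ as $J$.
Hence the image of $\rho_1^{-1}\rho_2-1$ lies in $W''\oplus W_1\oplus W_2$.

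The word $w$ fixes $W_1\oplus W_2$, and its compression to $W$ is $J^m$.
So a unit vector in the image of $h-1$ lies in $W\oplus W_1\oplus\dots\oplus W_{m+2}$ and has $W$-component at most $\|J^m|_{W''}\|$.
The left side of \eqref{eq:orth} is thus at most $4\|J^m|_{W''}\|^2$, which proves the claim.

\emph{Step 3. Conclusion.}
Suppose that the proposition fails with $C_2=C(k,\eta)$.
By Step 1, we can form $n+1$ disjoint blocks.
They give words $h_0,\dots,h_n$, and the same words in $\Gamma$ give elements $g_0,\dots,g_n$.
By \eqref{eq:rho} and Lemma \ref{lem:comp} (1), the value of $m_x$ on a word of bounded length differs from the corresponding word in the $\rho_\gamma$ by $O_{k,s}(r_0)$.
As $D(x)\ge s$, for small $r_0$ such a word is trivial in $\Gamma$ whenever its matrix is within $s/2$ of the identity.
It follows that $\|h_i-1\|\ge s/2$, since distinct elements have matrices at distance at least $s/2$.
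It also follows, by \eqref{eq:orth}, that the $g_i$ commute.

Let $p$ be the projection of $x$ to the core of $\langle g_0,\dots,g_n\rangle$.
The commuting unitary matrices $r_p(g_i)$ are within $O_{k,s}(r_0)$ of the $h_i$.
In a common eigenbasis, each of these $n+1$ matrices has a diagonal entry at distance at least $s/3$ from $1$.
Two of them have such an entry in the same position, so $\|(r_p(g_i)-1)(r_p(g_j)-1)\|\ge s^2/9$.
For small $r_0$, this contradicts \eqref{eq:orth}.
\end{proof}

\section{Construction of a circle action}\label{sec:circle}

In this section, we prove the following comparison.

\begin{prop}\label{prop:DH}
Let $\vep>0$ be small in terms of $\kappa$, and put $\Omega_\gamma\defeq\{x\in Y\mid d_x(\gamma)<\vep\}$.
There is $T=c\vep^2$ such that every critical $\gamma$ satisfies
\[P_\gamma(T)\le2^n\Vol(Z_\gamma\bs\Omega_\gamma).\]
\end{prop}

\subsection{A logarithm in the frame bundle}
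Let $\mathcal{P}$ be the bundle of unitary frames $u\colon\C^n\to T_xY$.
A pair $\Xi=(v,A)\in\C^n\oplus\mathfrak{u}(n)$ defines a complete flow $\Phi_\Xi^t$ on $\mathcal{P}$ by
\[\dot x=uv,\qquad\nabla_tu=uA.\]
This flow commutes with $\Gamma$.
We shall solve the equation
\begin{equation}\label{eq:log}
\Phi_\Xi^1u=\gamma u
\end{equation}
for $\Xi$.
We use the norm $|v|+\|A\|$.
Call $\Xi$ \emph{admissible} if $|v|$ is less than a small constant and the spectrum of $A/2\pi i$ lies in $(-1/16,13/16)$.

Vary $u$ and $\Xi$ with a parameter $s$, and write $\dot\Xi=(\dot v,\dot A)$ for $\partial_s\Xi$.
Along the flow line, put $J=u^{-1}\partial_sx$, $B=u^{-1}\nabla_su$ and $\eta=(J,B)$.
The structure equations read
\[\partial_tJ+AJ=\dot v+Bv,\qquad\partial_tB+[A,B]=\dot A+R_u(v,J),\]
where $R_u$ is the curvature tensor in the frame $u$.
With $\mathbf{A}(J,B)\defeq(AJ,[A,B])$, they become
\begin{equation}\label{eq:var}
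\partial_t\eta+\mathbf{A}\eta=\dot\Xi+O(|v||\eta|).
\end{equation}
The maps $e^{t\mathbf{A}}$ are isometries. Hence
\[\eta(1)=e^{-\mathbf{A}}\eta(0)+\Psi\dot\Xi+O\bigl(|v|(|\eta(0)|+|\dot\Xi|)\bigr),\qquad\Psi\defeq\int_0^1e^{-t\mathbf{A}}\,dt.\]
For admissible $\Xi$, we have $\|\mathbf{A}\|\le\frac78\cdot2\pi$.
The series of $z/(1-e^{-z})$ has radius of convergence $2\pi$, so $\|\Psi^{-1}\|\le C$.

By the implicit function theorem, the admissible solutions $(u,\Xi)$ of \eqref{eq:log} form a manifold whose projection to $\mathcal{P}$ is a local diffeomorphism.
For a variation through solutions, $\eta(1)=\eta(0)$.
Together with \eqref{eq:var}, this gives
\begin{equation}\label{eq:der}
\dot\Xi=\mathbf{A}\eta(0)+O(|v||\eta(0)|),\qquad\eta(t)=\eta(0)+O(|v||\eta(0)|)\quad(0\le t\le1).
\end{equation}
In particular, if $u$ moves by parallel transport at unit speed, then
\begin{equation}\label{eq:par}
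|\dot v|\le C,\qquad\|\dot A\|\le C|v|.
\end{equation}

The flow line from $x$ to $\gamma x$ has length $|v|$, and its velocity in a parallel frame is $e^{tA}v$.
Thus $u^{-1}\exp_x^{-1}(\gamma x)=\int_0^1e^{tA}v\,dt+O(|v|^2)$.
Since $\int_0^1e^{tA}dt$ has bounded inverse,
\begin{equation}\label{eq:disp}
d_x(\gamma)\le|v|\le Cd_x(\gamma).
\end{equation}

Over $F_\gamma$, equation \eqref{eq:log} has the solution $(0,A_0)$, where $A_0$ is the logarithm of $d\gamma$ with eigenvalues $2\pi ia_j$.
It is admissible because $\gamma$ is critical.
For $x\in\Omega_\gamma$, continue this solution in a parallel frame along the normal geodesic from $F_\gamma$ to $x$.
At a point $y$ of this geodesic, \eqref{eq:disp} and Lemma \ref{lem:comp} (4) give $|v|\le C\vep e^{-\kappa d(x,y)}$.
Then \eqref{eq:par} gives $\|A-A_0\|\le C\vep$.
So the solution stays in a compact set of admissible pairs and extends to $x$, however long the geodesic is.

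We obtain a smooth solution $\Xi(u)$ over $\Omega_\gamma$.
By uniqueness of continuation, it is $\U(n)$-equivariant and $Z_\gamma$-invariant.
Thus $\xi(x)\defeq u\,v(u)$ is a $Z_\gamma$-invariant vector field on $\Omega_\gamma$, and it vanishes exactly on $F_\gamma$.

\begin{lem}\label{lem:flow}
On $U\defeq\{x\in\Omega_\gamma\mid|\xi(x)|<\vep\}$, the field $\xi$ has a complete flow $\varphi_t$ with $\varphi_1=\gamma$.
For $0\le t\le1$, the differential $d\varphi_t$ is within $C|\xi|$ of a unitary map.
Along $F_\gamma$, it equals $e^{tA_0}$.
\end{lem}
\begin{proof}
Let $u$ lie over $U$, and put $\Xi=\Xi(u)$.
Since $\gamma$ commutes with $\Phi^t_\Xi$, the pair $(\Phi_\Xi^tu,\Xi)$ solves \eqref{eq:log} for every $t$.
Its base point stays in $\Omega_\gamma$ by \eqref{eq:disp}.
Uniqueness of continuation gives $\Xi(\Phi_\Xi^tu)=\Xi$.
The base curve is therefore an integral curve of $\xi$, on which $|\xi|$ is constant, and it reaches $\gamma x$ at time one.
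In the frames $u$ and $\Phi_\Xi^tu$, the map $d\varphi_t$ sends $J(0)$ to $J(t)$.
The remaining assertions follow from \eqref{eq:der}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:DH}}
As $\gamma$ has finite order, $\varphi_t$ is a circle action.
It need not be holomorphic or isometric, so we average the K\"ahler form and the metric $g$:
\[\omega'\defeq\int_0^1\varphi_t^*\omega\,dt,\qquad g'\defeq\int_0^1\varphi_t^*g\,dt.\]
These tensors are invariant under the flow, because $\varphi_1$ preserves $\omega$ and $g$.
By Lemma \ref{lem:flow}, they are within $C\vep$ of $\omega$ and $g$, and they equal them along $F_\gamma$.
Hence $\omega'$ is symplectic and $0<\omega'^n\le2^n\omega^n$.

Choose a $\gamma$-invariant primitive of $\omega$ on $Y$, let $\vartheta'$ be its average, and put $H'\defeq\vartheta'(\xi)$.
Then $dH'=-\iota_\xi\omega'$ and $H'|_{F_\gamma}=0$.
These two properties determine $H'$ on the component of $U$ containing $F_\gamma$, so $H'$ is $Z_\gamma$-invariant there.
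Its only critical locus is $F_\gamma$, where it has a Morse--Bott minimum with quadratic part $H$.

The $g'$-gradient of $H'$ has length at least $|\xi|/2$, and $|\xi|$ is $C$-Lipschitz by \eqref{eq:par}.
Along a gradient line issuing from $F_\gamma$, we therefore have $d|\xi|^2/dH'\le C$, and so
\[|\xi|^2\le CH'.\]
The set $\{|\xi|\le\vep/2\}$ is closed and lies within bounded distance of $F_\gamma$, so it is compact modulo $Z_\gamma$.
For a suitable $T=c\vep^2$, the gradient lines thus stay in this set until $H'=T$.

For $t\le T$, let $M_t$ be the region that they sweep out up to level $t$, together with $F_\gamma$.
Then $Z_\gamma\bs M_T$ is a compact symplectic orbifold with boundary, with a Hamiltonian circle action whose moment map has no critical value in $(0,T]$.
By the Duistermaat--Heckman theorem \cite{DH}, whose proof applies unchanged to orbifolds, the symplectic volume of $Z_\gamma\bs M_t$ is a polynomial in $t\in[0,T]$.
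The function $P_\gamma(t)$ is a polynomial for the same reason.

The equivariant symplectic neighborhood theorem identifies $(U,\omega',H')$ with $(N_{F_\gamma},\omega_N,H)$ near $F_\gamma$.
So the two polynomials agree for small $t$, and hence coincide. We conclude that
\[P_\gamma(T)=\int_{Z_\gamma\bs M_T}\frac{\omega'^n}{n!}\le2^n\Vol(Z_\gamma\bs\Omega_\gamma).\]
\qed

\section{Completion of the proof of the main theorem}\label{sec:end}

Fix $\vep$ for which Propositions \ref{prop:families} and \ref{prop:DH} hold, and put $t\defeq2/\lambda\le C/n$.
We separate the critical elements by comparing $b(\gamma)$ with a constant $\delta_0>0$.
The constants in Subsection \ref{subsec:smallangle} do not depend on $\delta_0$ until it is chosen there.

\subsection{Elements with a small angle}\label{subsec:smallangle}
Call two critical elements \emph{similar} if they commute and, in a common eigenbasis, $a_j/2\le a_j'\le2a_j$ for all $j$.
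Their valuations then differ by a factor of at most two.
Among the conjugacy classes of critical elements with $b(\gamma)<\delta_0$, choose a maximal collection $\calS$ such that elements of different classes in $\calS$ are never similar.
By maximality, an invariant section with $v_\gamma\ge2m$ for the classes in $\calS$ has $v_\gamma\ge m$ for every critical $\gamma$ with $b(\gamma)<\delta_0$.

By Lemma \ref{lem:growth} and Proposition \ref{prop:DH}, and by unfolding,
\begin{equation}\label{eq:unfold}
\sum_{[\gamma]\in\calS}P_\gamma(t)\le C^n\int_X\ \sum_{\substack{\gamma\in\Gamma,\ [\gamma]\in\calS\\ d_x(\gamma)<\vep}}(b(\gamma)+t)^n\,dx.
\end{equation}
We estimate the inner sum on each of the $C^nD^{-2}$ families of Proposition \ref{prop:families}.
Two terms in one family with the same pattern are similar, and hence conjugate.
Their angle vectors therefore differ by a permutation of the nonzero entries.
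Put $b_1\defeq n^{-1+\sigma/8}$, with $\sigma$ as in Proposition \ref{prop:tail}.

First consider the terms with $b(\gamma)\ge b_1$.
They have at most $n^{1-\sigma/8}$ nonzero angles, each in one of $O(\log n)$ dyadic intervals.
Counting patterns and permutations, a family contains $e^{o(n)}$ such terms.
By Proposition \ref{prop:tail}, they contribute to \eqref{eq:unfold} at most
\[C^n(\delta_0+t)^n\int_XD^{-2}\le\bigl(C(\delta_0+t)\bigr)^nV.\]
We now fix $\delta_0$, depending only on $\kappa$, so that this is at most $2^{-n}V$ for large $n$.

Next consider the terms with $b(\gamma)<b_1$.
In a family, the number of them with a given pattern is at most
\[\min\{n!,(2/D)^n\}\le n^{(1-\sigma/4)n}(2/D)^{\sigma n/4}.\]
By Proposition \ref{prop:patterns}, the number of patterns is at most $(C\log n)^nD^{-\sigma n/4}$.
Since $t\le b_1$, these terms contribute at most
\[C^nb_1^n\,n^{(1-\sigma/4)n}(\log n)^n\int_XD^{-2-\sigma n/2}\le\bigl(Cn^{-\sigma/8}\log n\bigr)^nV.\]
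Altogether, for large $n$,
\begin{equation}\label{eq:II}
\sum_{[\gamma]\in\calS}P_\gamma(t)\le2^{1-n}V.
\end{equation}

\subsection{The remaining elements}
Let $\mathcal{F}$ be the set of fixed loci of critical elements with $b(\gamma)\ge\delta_0$.
They have codimension at most $k\defeq\lceil1/\delta_0\rceil$.
To $F\in\mathcal{F}$, attach the weighted locus $\bfw_F$ of kind (ii) with weight $\delta_0$.
Then $v_\gamma\ge v_{\bfw_F}$ whenever $F_\gamma=F$ and $b(\gamma)\ge\delta_0$.
By \eqref{eq:Theta} and $t\le C/n$,
\[P_{\bfw_F}(t)\le C\Vol(\Gamma_F\bs F).\]

For $0<r_0<\vep/2$, let $\mathcal{N}(x)$ be the number of $F\in\mathcal{F}$ within distance $r_0$ of $x$.
A commuting family has at most $2^n$ fixed loci, so Proposition \ref{prop:families} gives $\mathcal{N}\le C^nD^{-2}$.
By Proposition \ref{prop:tail},
\[\int_{\{D<s\}}\mathcal{N}\le(Cs^{\sigma/2})^nV.\]
Fix $s\le\delta$ so that the right side is at most $V$, and then fix $r_0$ as in Proposition \ref{prop:sunflower}.
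We get $\int_X\mathcal{N}\le(n^{C_2}+1)V$.

By Lemma \ref{lem:comp} (5), the tube of radius $r_0/2$ around $F$ has volume at least $c\Vol(\Gamma_F\bs F)$ modulo $\Gamma_F$.
Pushing it outward by $r_0/2$ shows that the tube of radius $r_0$ is larger by a factor at least $(\cosh(\kappa r_0/2))^{2n-1}$.
Summing over the $\Gamma$-orbits in $\mathcal{F}$, we obtain
\begin{equation}\label{eq:I}
\sum_{[F]}P_{\bfw_F}(t)\le C\bigl(\cosh(\kappa r_0/2)\bigr)^{1-2n}\int_X\mathcal{N}\le e^{-cn}V.
\end{equation}

\subsection{Proof of Theorems \ref{thm:obstruction} and \ref{main}}
Take the weighted loci of kind (i) given by representatives of $\calS$, together with the $\bfw_F$ for representatives of $\Gamma\bs\mathcal{F}$.
They satisfy (A) by construction.
They satisfy (B), after decreasing $c$, by \eqref{eq:II} and \eqref{eq:I}.
This proves Theorem \ref{thm:obstruction}.

Proposition \ref{prop:count} and Lemma \ref{lem:RT} now give, for large divisible $m$,
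\[h^0(\widetilde X,mK_{\widetilde X})\ge(1-e^{-cn})V(\lambda m)^n-o(m^n).\]
Since $n!\,V=\int_X\omega^n$, this proves Theorem \ref{main} (2), and (1) follows.
If $\omega$ is K\"ahler--Einstein, then $\lambda[\omega]=K_{\mathrm{orb}}$, which gives Corollary \ref{cor}. \qed

\end{document}
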